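# Non-invertible partially hyperbolic maps of 3-manifolds are homotopic to algebraic ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which closed 3-manifolds, and which homotopy classes, carry a non-invertible partially hyperbolic endomorphism. Every such map is homotopic to an algebraic partially hyperbolic map of a flat, Nil or Sol manifold. In particular, partial hyperbolicity forces invertibility when the fundamental group is not virtually solvable. No transitivity or dynamical coherence is assumed.

## 1. Introduction

Let $M$ be a closed connected 3-manifold. A $C^1$ local diffeomorphism $f:M\to M$ is a *partially hyperbolic endomorphism* if it preserves continuous bundles $E^s\subset E^{cs}\subset TM$ of ranks 1 and 2 and, for some $N$, the norms $\lambda^s,\lambda^c,\lambda^u$ of $Df^N$ on $E^s$, $E^{cs}/E^s$, $TM/E^{cs}$ satisfy at every point
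$$\lambda^s<\lambda^c<\lambda^u,\qquad \lambda^s<1<\lambda^u .$$
Equivalently, there is a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ over the space of full orbits. For diffeomorphisms this is the usual definition. For non-invertible maps, $E^c$ and $E^u$ depend on the choice of a past and need not be bundles on $M$.

The basic classification problem asks which manifolds and homotopy classes carry such maps.

### Previous results

*Diffeomorphisms in dimension three.* Brin, Burago and Ivanov [BBI, BI] found the first topological obstructions. Hammerlindl and Potrie treated virtually solvable fundamental groups [HP2] and determined the admissible Seifert manifolds [HP3]. Fenley and Potrie [FP] show that chain-transitive examples are collapsed Anosov flows when $\pi_1(M)$ has exponential growth. They announce joint work with Hammerlindl removing chain transitivity. All these results assume invertibility.

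*Endomorphisms.* Hall and Hammerlindl [HH1, HH2, HH3] classified the two-dimensional case, where the splitting is $E^c\oplus E^u$; see also [AR]. I know of no corresponding result in dimension three. To my knowledge it was open even whether $\Sigma\times S^1$ carries a non-invertible example when $\Sigma$ has genus at least two.

### New results

Call a map *algebraic* if $M$ is a quotient of $G=\mathbb R^3$, Nil or Sol by isometries, and the map is induced by an automorphism of $G$ followed by a translation.

**Theorem A.** *Every non-invertible partially hyperbolic endomorphism of a closed 3-manifold is homotopic to an algebraic partially hyperbolic endomorphism. More precisely, a self-covering of $M$ with at least two sheets is homotopic to a partially hyperbolic endomorphism if and only if either*

1. *$M$ is flat or Nil, and the linear part of the covering has three real eigenvalues of distinct moduli, at least one of modulus less than 1; or*
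2. *$M$ is the mapping torus of a hyperbolic automorphism of $\mathbb T^2$, and the covering acts trivially on $H^1(M;\mathbb R)$.*

**Theorem B.** *A closed 3-manifold carries a non-invertible partially hyperbolic endomorphism if and only if it is*

- *one of the four flat manifolds with holonomy group of order at most 2;*
- *a Nil manifold with base orbifold $\mathbb T^2$ or $S^2(2,2,2,2)$; or*
- *the mapping torus of a hyperbolic automorphism of $\mathbb T^2$.*

**Corollary C.** *If $\pi_1(M)$ is not virtually solvable, every partially hyperbolic endomorphism of $M$ is a diffeomorphism.*

On those manifolds, therefore, every classification or ergodicity theorem for diffeomorphisms also holds for endomorphisms. The analogue of Theorem A fails for diffeomorphisms [BGHP] and for surface endomorphisms [HH3]. The stable bundle cannot be dropped from the hypotheses, as $\mathrm{id}\times(z\mapsto z^2)$ on $\Sigma\times S^1$ shows.

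### Method

The central step uses the key idea of [HP3, §8]. Put a foliation of a circle bundle in horizontal/vertical position, and consider a flow along its leaves. If the vertical leaves contain no closed or one-ended orbits, the long-time displacement of the flow gives a nowhere-zero vector field on the base.

In [HP3] this is applied to the center flow, which does not exist here. We apply it to the *stable* flow. This needs two further ingredients: a construction of center-stable branching foliations for endomorphisms (§2), and an area estimate that uses the degree of $f$ to exclude one-ended stable leaves (§4). A second use of the displacement excludes complex eigenvalues on $\mathbb T^3$ (§5).

### Results used without proof

Foliations have $C^1$ leaves and a continuous tangent plane field. We use geometrization, the standard structure of flat, Nil and Sol manifolds [Sc], and the following.

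**(R1)** [To, WW, YW] A closed orientable 3-manifold that covers itself nontrivially is finitely covered by a torus bundle over $S^1$, or by $\Sigma\times S^1$ for a closed orientable surface $\Sigma$.

**(R2)** [BI, Theorem 7.2; BFP, Theorem 3.3] Let $E$ be a continuous cooriented plane field on $M$. A *branching foliation* is a family of complete immersed surfaces tangent to $E$ that covers $M$, has no topological crossings, and is closed under limits. Given one, and $\varepsilon>0$, there are a foliation $\mathcal F$ with $T\mathcal F$ $\varepsilon$-close to $E$ and a continuous map $h$ $\varepsilon$-close to the identity, such that the restrictions of $h$ to the leaves of $\mathcal F$ are, up to coverings and reparametrization, the surfaces of the family.

**(R3)** (Novikov's theorem; see [So] for this regularity.) Suppose a cooriented foliation of an oriented $M$ has no Reeb components and no sphere leaves. Then $\pi_2(M)=0$, the leaves in $\widetilde M$ are properly embedded planes, and no transverse path in $\widetilde M$ meets a leaf twice.

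**(R4)** (Brittenham [Br], as stated in [HP3, Theorem 1.6].) Let $\mathcal F$ be a foliation without compact leaves of a circle bundle over a closed oriented surface of genus at least two. A homeomorphism isotopic to the identity carries $\mathcal F$ to a foliation each of whose leaves is *vertical* (a union of fibers) or *horizontal* (transverse to the fibers).

**(R5)** (Poincaré–Bendixson and Kneser; see [He] and [HP3, §3].) Consider a continuous surface flow without fixed or periodic points.

- On the plane, no half-orbit is bounded, and an orbit meets a transverse arc at most once.
- On the open cylinder, every orbit contained in a limit set is properly embedded.
- On the torus, the flow is a reparametrized suspension with irrational rotation number. Hence orbits advance uniformly in an irrational homological direction, and any two orbit closures meet.

**(R6)** [Le] Every self-map of an infra-nilmanifold is homotopic to an affine map.

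**(R7)** [LB] Cohomologous nonsingular closed smooth 1-forms on $\mathbb T^3$ are isotopic.

**(R8)** [HP1, Theorem B.6] Let $\mathcal F$ be a foliation without compact leaves of a hyperbolic mapping torus. In the universal cover, its leaves lie at uniformly bounded distance from leaves of one of the two weak foliations of the suspension flow.

## 2. A foliation that carries the stable flow

The intersection of all subgroups of $\pi_1(M)$ of index at most $k$ is preserved by every endomorphism. So $f$ lifts, with the same degree, to a finite cover lying over any prescribed finite cover. In §§2–3 we therefore assume that $E^s$, $E:=E^{cs}$ and $TM$ are oriented.

Let $X$ be the positive unit vector field in $E^s$. By the stable manifold theorem it is uniquely integrable. Its flow $\phi$ has no closed orbits, since their iterates would be arbitrarily short. A *transversal* is a piecewise $C^1$ path positively transverse to $E$.

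We use small charts $(x,y,z)$, compatible with the orientations, in which $X$ is nearly parallel to $\partial_x$ and $E$ is nearly horizontal. A *square* is a set $D=\{x=\mathrm{const},\ |y|,|z|<1\}$ compactly contained in such a chart. Its *core* is $\{|y|,|z|<1/4\}$. On $D$, the field $E$ defines a continuous equation $z'=a(y,z)$ with $|a|<1/10$. Its *solutions*, which we identify with their graphs, need not be unique.

**Lemma 2.1** (cf. [BI, Proposition 3.1]). *If $\gamma$ is a solution, then $(s,y)\mapsto\phi_s\gamma(y)$ is locally a homeomorphism onto a $C^1$ surface tangent to $E$. The holonomy of $\phi$ between squares takes solutions to solutions, preserving their directions and sides.*

*Proof.* Take a smooth vector field $X'$ close to $X$. Let $X_n$ be the unit field along $(Df^n)^{-1}X'$, oriented like $X$. Then $X_n\to X$ uniformly, so the flows $\phi^n$ converge to $\phi$.

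Fix $R$ and a compact piece of $\gamma$, and put $S_n=\phi^n_{[-R,R]}\gamma$. Then $f^nS_n$ consists of $X'$-orbit segments through $f^n\gamma$ whose lengths tend to zero. By domination, $f^n\gamma$ stays uniformly transverse to $X$. So for large $n$, $f^nS_n$ is a $C^1$ immersed surface making a small angle with $E$. By domination again, the angle between $S_n$ and $E$ tends to zero.

In any square, $S_n$ thus cuts out graphs $z_n$ with $z_n'-a(y,z_n)\to0$. Their limit is the holonomy image of $\gamma$, which is therefore a solution. The saturation of $\gamma$ is locally a graph over the $(x,y)$-plane containing an orbit and a solution through each of its points. Hence it is $C^1$ and tangent to $E$. Directions and sides are preserved by continuity in $s$. ∎

Following the strategy of Burago and Ivanov, we extend ordered families of incomplete surfaces along extremal curves. We will not need the result to be $f$-invariant, which allows a short construction.

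An *ordered system* is a $C^1$ immersion $\iota:\Omega\to M$ tangent to $E$, with a total order on each fiber $\iota^{-1}(p)$, such that:

- $\Omega$ is a countable disjoint union of planes and at most one closed surface;
- $X$ lifts to a complete flow on $\Omega$;
- **(O)** if $b<b'$ lie in one fiber, then the local sheet through $b$ lies weakly below the local sheet through $b'$, and their points are ordered in the same way wherever these sheets meet.

By (O), the flow preserves the orders.

Fix a square $D$. An *arc* is a component of $\iota^{-1}(D)$. It parametrizes a solution over an open $y$-interval. Order the points of $\Omega$ over each vertical segment of $D$ first by height and then by the fiber order. Given invariance under the flow, (O) says exactly that two distinct arcs keep the same order throughout their common domain.

A *cut* at $p$ is an initial segment of $\iota^{-1}(p)$. The flow acts on cuts. The cuts and points over a vertical segment together form a totally ordered set, in which two different cuts at the same point are separated by a point of $\Omega$.

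A *track* $\sigma$ is a solution $\gamma$ with a cut $\sigma(y)$ at each $\gamma(y)$, such that every arc stays on one side of $\sigma$ throughout their common domain. A track is *minimal* if, for each $y$, it lies weakly below every track starting at $\sigma(y)$, on a right neighborhood of $y$. Both notions are local and, by Lemma 2.1, invariant under holonomy.

Strict inequality between tracks is an open condition. Consequently:

> (∗) Two minimal tracks in a square keep a fixed strict order until they first agree, and they agree from then on.

**Lemma 2.2.** *Every cut at a point $(y_0,z_0)$ with $y_0<3/4$ and $|z_0|<1/2$ starts a minimal track over $[y_0,3/4]$.*

*Proof.* Solutions from this point cannot leave through the top or bottom of $D$. A track amounts to such a solution $\gamma$ and a label, "below" or "above", for each arc whose domain meets $[y_0,3/4]$. The conditions are:

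- each arc lies weakly on its labelled side of $\gamma$;
- the labels respect the order of arcs;
- the labels agree with the initial cut.

These conditions are closed, and each involves at most two arcs. By the theorems of Arzelà–Ascoli and Tychonoff, it suffices to satisfy them for finitely many arcs.

Subdivide the interval at the endpoints of their domains and proceed from left to right. On each open subinterval the arcs present are totally ordered. Label an arc "below" if it is at most an arc that was already so labelled, or at most an arc whose height at the left endpoint is less than that of $\gamma$. Label the others "above". This agrees with the earlier labels. Let $\alpha$ be the highest arc below and $\beta$ the lowest arc above. Continue $\gamma$ by $\max(\alpha,\min(\gamma_0,\beta))$, where $\gamma_0$ is any continuation as a solution and absent terms are omitted. Maxima and minima of solutions are solutions, so tracks exist.

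Now take the infimum of the solutions of all tracks from the given cut, and label an arc "below" if it is below all those tracks. This is the lowest track. It is minimal, because a competitor starting at a later point can be concatenated with it and extended. ∎

**Lemma 2.3.** *Let $\Omega$ be an ordered system and $D$ a square.*

*(a) Suppose an arc $\alpha$ meets the core and its domain has right endpoint $y_0<3/4$. Then $\Omega$ is an open subsystem of an ordered system in which $\alpha$ continues over $[y_0,3/4)$. The same holds with left and right exchanged.*

*(b) If $p$ lies in the core, then $\Omega$ is an open subsystem of an ordered system whose image accumulates on $p$.*

*Proof.* In (a), take the cut at the limit point of $\alpha$ given by the arcs lying below $\alpha$ just before $y_0$. In (b), take any cut at $p$, and let $y_0$ be the $y$-coordinate of $p$. Let $\sigma$, with solution $\gamma$, be a minimal track from this cut over $J=[y_0,3/4)$.

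Add the strip $\mathbb R\times J$, mapped by $(s,y)\mapsto\phi_s\gamma(y)$, and assign to $(s,y)$ the cut $\phi_s\sigma(y)$. The cuts order new points against old points, and against new points with different cuts. It remains to order new points with equal cuts.

*Ties.* Distinct points $(s,y)$ and $(s',y')$ are tied when $(y,y',s-s')$ belongs to
$$\mathcal R=\{(y,y',t)\in J\times J\times\mathbb R:\ t\ne0,\ \phi_t\sigma(y)=\sigma(y')\}.$$
Here $|t|$ is bounded below, and $y\neq y'$ because $\phi$ has no closed orbits. Apply (∗) to $\sigma$ and its holonomy images. It shows that $\mathcal R$ is closed, that it is locally an arc on which $y'$ increases with $y$, and that this arc always continues forward.

Follow a component of $\mathcal R$ backward. The coordinates $y,y'$ converge in $J$. If $t$ has a finite accumulation value, the limit point belongs to the component. So there are two possibilities.

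- The time $t$ tends to $\pm\infty$. Put $(s,y)<(s',y')$ exactly when $t\to-\infty$.
- The component has a first point. There, compare the two left germs by holonomy, and order the tie as those germs are ordered.

The left germ at a parameter greater than $y_0$ is that of $\sigma$. The left germ at $y_0$ is that of $\alpha$ in (a), and a formal germ below everything in (b). At a first point the two germs are strictly ordered, by (∗) or by the definition of a track. The rule is antisymmetric, invariant under the flow, and constant on components of $\mathcal R$.

*Transitivity.* Given three tied points, follow their ties backward simultaneously until one cannot be continued. If all three time differences stay bounded, preorder the points by their left germs at that moment. Otherwise preorder them by the limits of their time differences, regarding a bounded difference as an equivalence. In both cases the three points are not all equivalent, and our rule orders every inequivalent pair according to this total preorder. So one point is above both others or below both others, and there is no cycle.

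*Property (O).* For an old point and a new point, (O) follows from the definition of a track and the choice of initial cut. New points with different cuts are separated by an old point. A tie persists to the right with the same order. To the left it either persists or becomes the strict order of germs that defined it.

*Gluing.* In (b), discard $\mathbb R\times\{y_0\}$ and keep the open strip as a new component.

In (a), $\alpha$ lies in a planar component, since it would extend in a closed one. By (R5), the saturation of its last portion is an embedded strip $\mathbb R\times(y_0-\delta,y_0)$. Glue $\mathbb R\times(y_0-\delta,3/4)$ along it. The result is Hausdorff: if $\phi_{s_n}\alpha(y_n)$ converged in $\Omega$ with $s_n\to s$ and $y_n\to y_0$, then $\alpha$ would extend to $y_0$. It is simply connected and noncompact, hence a plane. Lemma 2.1 supplies the $C^1$ structure. ∎

**Proposition 2.4.** *For every small $\varepsilon$ there are $\mathcal F$ and $h$ as in (R2), and a continuous flow $\psi$ along the leaves of $\mathcal F$, such that $h\psi_t=\phi_th$. Given an embedded closed connected surface $T$ tangent to $E$, we may arrange that $h$ restricts to a covering of $T$ on some leaf.*

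*Proof.* Choose finitely many squares so that every point is within flow time 1 of a core. Start with $\Omega=T$ or $\Omega=\varnothing$. Each stage has countably many arcs. So we can apply Lemma 2.3 countably many times in such a way that every arc meeting a core is eventually extended over $(-3/4,3/4)$, and the image becomes dense in the cores.

The union is an ordered system with dense image. Each of its points lies at the center of a compact intrinsic disc of uniform radius, so its components are complete. By (O) they have no topological crossings. Crossing is an open condition, so adding all limit surfaces gives a branching foliation, as in [BI, Lemma 7.1]. Apply (R2).

Define $\psi$ by lifting $\phi$ through $h$ on each leaf. By completeness, $h$ embeds small plaques in local graphs. These embeddings vary continuously with the plaque, hence so do their inverses. Thus $\psi$ is continuous. ∎

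The flow $\psi$ has no fixed or periodic points, because $\phi$ has none.

## 3. Consequences

**Proposition 3.1.**

*(a) $\mathcal F$ has no Reeb components or sphere leaves, so (R3) applies.*

*(b) There is no closed transversal in $\widetilde M$.*

*(c) Every embedded closed connected surface tangent to $E$ is an incompressible torus.*

*(d) Every stable arc $J\subset\widetilde M$ satisfies $\operatorname{length}J\le C\operatorname{vol}N_1(J)$, where $N_1(J)$ is its unit neighborhood. The same holds for transversals whose angle with $E$ is at least $\theta>0$, with $C=C(\theta)$.*

*(e) Suppose no embedded closed surface is tangent to $E$. Then any two points of $M$ are joined by a transversal, and some smooth closed 2-form $\omega$ is at least the area form on $E$.*

Part (d) is the length-versus-volume inequality of [BBI, BI]. Part (e) follows Sullivan [Su].

*Proof.* (a) Compact leaves carry $\psi$, so they are tori. Suppose there is a Reeb component, with universal cover $D^2\times\mathbb R$. Choose the sign of the height so that it is proper and bounded below on an interior leaf $P$.

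By (R5) on the boundary torus, there is a time $T$, of suitable sign, for which $\psi_T$ lowers the height by at least 2 on the boundary. It then lowers the height by at least 1 on a uniform neighborhood of the boundary. This neighborhood contains all of $P$ outside a compact set. So $P$ contains bounded half-orbits, contradicting (R5).

(b) A closed transversal is transverse to $\mathcal F$ once $\varepsilon$ is small enough.

(c) The surface $T$ carries $\phi$, so it is a torus. Let a leaf $L$ cover it via $h$. An essential loop in $T$ that is trivial in $M$ would give a proper line in $\widetilde L$ that is bounded in $\widetilde M$. This contradicts (R3).

(d) A leaf of $\widetilde{\mathcal F}$ meets a small foliation box in at most one plaque. Within the leaf, an orbit meets a transverse arc at most once. Hence $\psi$-orbits spend uniformly bounded time in unit balls of $\widetilde M$. Since $h$ is onto and close to the identity, the same holds for $\phi$, and the inequality follows.

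A transversal of angle at least $\theta$ that returned sufficiently close to itself after length at least 1 could be closed up, contradicting (b). This gives the second inequality.

(e) Let $U$ be the open set of endpoints of nontrivial transversals from $p$. A transversal starting in $\overline U$ continues in $U$. So at a point of $\partial U$, any closed cone of directions strictly above $E$ locally points into $U$, and the opposite cone points outside $\overline U$. It follows that $\partial U$ is locally a Lipschitz graph with tangent plane $E$ everywhere. It is therefore an embedded closed $C^1$ surface, and must be empty. Thus $U=M$.

In particular, every point lies on a smooth embedded closed transversal. Take a thin neighborhood $S^1\times D^2$ of it and pull back a bump area form from $D^2$. This closed form is nonnegative on $E$ and positive on $E$ near the curve. A large multiple of a finite sum of such forms gives $\omega$. ∎

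## 4. Products of a surface and a circle

From now on, $f$ has $d\ge2$ sheets.

**Theorem 4.1.** *$M$ is finitely covered by a torus bundle over the circle.*

Suppose not. By (R1) and Proposition 3.1(a), after lifting we may assume that $M=\Sigma\times S^1$, with $\Sigma$ hyperbolic and all bundles oriented. We use a product metric and write $\pi$ for the projection to $\Sigma$ or $\mathbb H^2$.

### Step 1. There are no compact leaves

Let $\zeta$ be the fiber class, which generates the center of $\pi_1(M)$. The element $f_*\zeta$ centralizes a subgroup of finite index, so $f_*\zeta=\zeta^m$. The induced endomorphism of $\pi_1(\Sigma)$ has image of finite index. It is onto, since proper finite-index subgroups have larger rank, and hence is an automorphism. Therefore $|m|=d$.

An invertible integer matrix has no eigenvalue $m$. So there is $a\in H^1(M;\mathbb Z)$ with $f^*a=ma$ and $a(\zeta)\neq0$. The group $\ker a$ embeds in $\pi_1(\Sigma)$, so it contains no $\mathbb Z^2$.

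Choose a smooth $u:\widetilde M\to\mathbb R$ with $u(\gamma p)=u(p)+a(\gamma)$ for deck transformations $\gamma$. The function $u\tilde f-mu$ is bounded. As in Franks [Fr], the limit
$$\tau=\lim_{n\to\infty} m^{-n}\,u\circ\tilde f^{\,n}$$
is continuous, has the same equivariance as $u$, and is constant on stable leaves.

On a compact leaf of $\mathcal F$, the function $\tau h$ defines a circle-valued first integral of $\psi$. It is constant by (R5), so $a$ vanishes on this incompressible torus. That is impossible. The same argument excludes embedded closed surfaces tangent to $E$, so the form $\omega$ of Proposition 3.1(e) exists.

Apply (R4), and transport $\mathcal F$, $\psi$ and $h$ by the resulting homeomorphism. The map $h$ remains homotopic to the identity. In $\widehat M=\mathbb H^2\times S^1$, every vertical leaf is a cylinder $\ell\times S^1$, where $\ell$ is a properly embedded $C^1$ line. An orbit in such a cylinder is *one-ended* if it is properly embedded and both its ends go to the same end of the cylinder.

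### Step 2. There are no one-ended orbits

Suppose a vertical leaf $L\subset\widehat M$ contains a one-ended orbit. By the Jordan curve theorem, it bounds a closed half-plane $\Delta\subset L$.

The lift of $h$ restricts to a proper map $j:L\to\widehat M$. Give $L$ the $C^1$ structure and complete metric induced by $j$, so that $j$ is an immersion tangent to $E$. By uniform continuity of $h$, each fiber of $L$ is homotopic to a nearby piecewise $C^1$ loop of uniformly bounded length. In general position, that loop contains an essential simple loop. We obtain essential simple loops $c_0,c_1,\dots$ of bounded length that go out to the end in question and all meet $\partial\Delta$.

The map $f$ lifts to a $d$-fold covering $\hat f$ of $\widehat M$. Fix $n$ and pull $j$ back by $\hat f^n$. Since $j$ is an isomorphism on fundamental groups, we obtain the connected $d^n$-fold cover $L_n\to L$ and a proper complete immersion
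$$j_n:L_n\to\widehat M$$
tangent to $E$, again an isomorphism on fundamental groups.

Each $c_i$ has as preimage a simple loop $c_i^n$ of length at most $K_n$, independently of $i$. Choose $x_i\in\pi j_n(c_i^n)$. Then $R_i=d(x_0,x_i)\to\infty$. For large $i$, let $A_i\subset L_n$ be the annulus between $c_0^n$ and $c_i^n$. We estimate its area in two ways.

*Upper bound.* On $\widehat M$ we can write $\omega=d\eta$. Since $\omega$ is bounded, the function $x\mapsto\int_{\{x\}\times S^1}\eta$ is $C_1$-Lipschitz on $\mathbb H^2$, with $C_1$ depending only on $\omega$. The loop $j_n(c_i^n)$ and the fiber over $x_i$ cobound an annulus whose area is bounded in terms of $K_n$. Stokes' theorem gives
$$\operatorname{area}A_i\le\Big|\int_{A_i}j_n^*\omega\Big|\le C_1R_i+C(n).$$

*Lower bound.* The half-plane $\Delta$ lifts to $d^n$ disjoint half-planes in $L_n$. Each is bounded by a stable orbit that crosses $A_i$.

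A path in $L_n$ transverse to $X$ that enters one of these half-planes cannot leave it. So at every point of its boundary, the half-plane contains a sector of diameter less than $1/2$ and area at least $C_0>0$. Complete surfaces tangent to $E$ are graphs on a uniform scale, so $C_0$ depends only on $E$ and $X$.

On each of the $d^n$ boundary orbits, choose points of $A_i$ whose projections lie at each integer distance from $x_0$ between $K_n+1$ and $R_i-K_n-1$. The corresponding sectors are disjoint and lie in $A_i$. Thus
$$\operatorname{area}A_i\ge C_0\,d^n\,(R_i-2K_n-3).$$

Letting $i\to\infty$ gives $C_0d^n\le C_1$. This is false for large $n$.

### Step 3. The displacement does not vanish

We now follow [HP3, §8]. The union $\Lambda\subset M$ of the vertical leaves is compact. For $p\in\Lambda$, lift its leaf to $\ell\times S^1$. Let $\delta(p,t)$ be the signed length along $\ell$ from $\pi p$ to $\pi\psi_tp$. This is a continuous cocycle on $\Lambda\times\mathbb R$.

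We claim that there is $T>0$ with $\delta(p,T)\ne0$ for all $p\in\Lambda$. Otherwise there are $p_n$ and $t_n\to\infty$ with $\delta(p_n,t_n)=0$. Pass to a subsequence along which $\max_{[0,t_n]}|\delta(p_n,\cdot)|$ either is bounded or tends to infinity. In the first case put $s_n=t_n/2$. In the second let $s_n$ realize the maximum. In both cases $s_n\to\infty$ and $t_n-s_n\to\infty$.

For a limit point $q$ of $\psi_{s_n}p_n$, the function $\delta(q,\cdot)$ is bounded above or below. So the orbit of $q$ lies in a half-cylinder. By (R5), either it or an orbit in its limit sets is properly embedded, hence one-ended. This contradicts Step 2 and proves the claim.

Now let $p\in\widetilde M=\mathbb H^2\times\mathbb R$ lie in a horizontal leaf. The fiber through $p$ meets no vertical leaf, so it is everywhere transverse to $\widetilde{\mathcal F}$. By (R3), it meets the leaf of $p$ only at $p$. Since $\psi_Tp\ne p$, we get $\pi\psi_Tp\neq\pi p$.

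Therefore
$$v(p)=\exp_{\pi p}^{-1}(\pi\psi_Tp)\in T_{\pi p}\mathbb H^2$$
is nonzero for every $p\in\widetilde M$. It is continuous and equivariant, so it descends to a map $M\to T\Sigma$ over $\pi$. Its restriction to $\Sigma\times\{\mathrm{pt}\}$ is a nowhere-zero vector field on $\Sigma$. This contradicts the Poincaré–Hopf theorem and proves Theorem 4.1. ∎

Thus $M$ is a flat, Nil or Sol manifold.

## 5. Flat and Nil manifolds

Write $M=\Gamma\backslash G$, with finite holonomy group $\Phi$. By (R6), $\tilde f$ is at bounded distance from an affine map inducing the same endomorphism of $\Gamma$. Its linear part $A$ is an automorphism normalizing $\Phi$. It is an integer matrix in the flat case, and induces one on $G/Z(G)$ in the Nil case.

**Lemma 5.1.** *$A$ has an eigenvalue of modulus less than 1.*

*Proof.* Otherwise, for each $\epsilon>0$, the map $A^{-1}$ is $(1+\epsilon)$-Lipschitz for some left-invariant metric. For a stable arc $J$, the diameter of $\tilde f^{-n}J$ then grows subexponentially, while its length grows exponentially. Since $G$ has polynomial volume growth, this contradicts Proposition 3.1(d). ∎

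In the Nil case the eigenvalues are $\lambda_1$, $\lambda_2$ and the nonzero integer $\lambda_1\lambda_2$. So we may assume $|\lambda_1|<1\le|\lambda_1\lambda_2|<|\lambda_2|$. In particular $\lambda_1,\lambda_2$ are real conjugate irrationals.

In the flat case, suppose first that the characteristic polynomial is reducible over $\mathbb Q$. Its roots are then a nonzero integer and conjugate irrationals with $|\lambda_1|<1<|\lambda_2|$, so the three moduli are distinct. If it is irreducible with real roots, the moduli are again distinct, since roots $\pm\lambda$ would force the third root to be rational. One case remains.

**Proposition 5.2.** *In the flat case, $A$ has no non-real eigenvalue.*

*Proof.* Suppose it does. Then the characteristic polynomial is irreducible. Lift to $\mathbb T^3$ and replace $f$ by $f^2$, so that all bundles are oriented and their orientations are preserved. The eigenvalues are now $\lambda>0$ and $\mu,\bar\mu$. Here $\mu$ is still non-real, because irreducibility excludes purely imaginary roots. One of $\lambda,|\mu|$ is less than 1 and the other is greater than 1. Let $\Pi$ be the real invariant plane of $\mu,\bar\mu$.

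*Claim: there are a linear functional $\xi\ne0$ and a constant $R$ such that*
$$\xi(q)-\xi(p)\ge-R\quad\text{whenever a transversal in }\mathbb R^3\text{ runs from }p\text{ to }q.\tag{1}$$

If an embedded torus is tangent to $E$, it is incompressible. Its lifts are identically cooriented separating planes at bounded distance from level sets of a linear functional. Transversals cannot cross them backward, which gives (1).

Otherwise fix $p_0$, and let $S$ be the semigroup of $v\in\mathbb Z^3$ for which a transversal runs from $p_0$ to $p_0+v$. By Proposition 3.1(b), $0\notin S$. So $0$ is not in the convex hull of $S$, and some $\xi\ne0$ is nonnegative on $S$. By Proposition 3.1(e) and compactness, every transversal extends at both ends to lattice translates of $p_0$ at bounded distance from its endpoints. This proves (1).

A stable arc, run in either direction, is a limit of transversals. So $\xi$ varies by at most $R$ on each stable leaf.

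Take a closed transversal in $\mathbb T^3$, with class $v\neq0$. Apply (1) to the images of its lift under $\tilde f^n$. This gives
$$0\le\xi(A^nv)=c\lambda^n+\operatorname{Re}(c'\mu^n)\qquad\text{for all }n\in\mathbb Z .$$
Since $\mu$ is non-real and $|\mu|\ne\lambda$, we must have $c'=0$. The integer vector $v$ is not an eigenvector, so $\ker\xi=\Pi$.

*Case $\lambda<1<|\mu|$.* For a stable arc $J$, the arcs $\tilde f^{-n}J$ have bounded $\xi$-extent. They also have bounded extent along $\Pi$, which $A^{-1}$ contracts. This contradicts Proposition 3.1(d).

*Case $|\mu|<1<\lambda$.* Put $H=\lim\lambda^{-n}\xi\circ\tilde f^n$. Then $H-\xi$ is continuous and periodic, $H\tilde f=\lambda H$, and $H$ is constant on stable leaves. By (1), $H$ is nondecreasing on transversals. It is strictly increasing: the forward iterates of a transversal on which $H$ is constant would have bounded diameter, contradicting Proposition 3.1(d).

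We next straighten the level sets of $H$. Let $Z_s$ be a smooth flow positively transverse to $E$. Approximate $H$ uniformly by a smooth $H'$ with $H'-\xi$ periodic, and put $H''=\int_0^1H'\circ Z_s\,ds$. The derivative of $H''$ along the flow is $H'Z_1-H'>0$. Both $H$ and $H''$ increase from $-\infty$ to $+\infty$ along each orbit of $Z$. Sliding along these orbits therefore carries $H$ to $H''$. By (R7), $dH''$ is isotopic to $\xi$.

After conjugating by a $\mathbb Z^3$-equivariant homeomorphism, we may thus assume $H=\xi$. Stable orbits now lie in planes parallel to $\Pi$, and $\tilde f$ permutes these planes. Identify $\Pi$ with $\mathbb C$ so that $A$ acts as multiplication by $\mu$.

The displacement $\phi_tp-p\in\mathbb C$ is nonzero for $t>0$. Let $\Theta(p,t)$ be a continuous argument of it on $\mathbb R^3\times(0,\infty)$.

For distinct $p,q$ in one plane, the ratio $(\tilde fq-\tilde fp)/(q-p)$ is nonzero and invariant under integer translations. It tends uniformly to $\mu$ as $|q-p|\to\infty$. So it has a continuous periodic argument $\rho(p,q)$, which tends to an argument $\theta\neq0$ of $\mu$. Choose the branch so that
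$$\Theta(\tilde fp,t')=\Theta(p,t)+\rho(p,\phi_tp)\qquad\text{whenever }\ \tilde f\phi_tp=\phi_{t'}\tilde fp.\tag{2}$$

For $v\in\mathbb Z^3$ we have $\Theta(p+v,t)-\Theta(p,t)=2\pi\kappa(v)$ for a homomorphism $\kappa$. By (2), $\kappa A=\kappa$, so $\kappa=0$. Hence $\Theta$ is bounded when $t$ ranges over a compact subset of $(0,\infty)$.

Fix $p$. Its forward orbit is unbounded, so there are times $t>1$ at which
$$D=|\phi_tp-p|=\max_{0\le s\le t}|\phi_sp-p|$$
is arbitrarily large. All the chords $\phi_tp-\phi_sp$ with $0\le s<t$ lie in one half-plane. So $\Theta(p,t)$ is within $\pi$ of $\Theta(\phi_{t-1}p,1)$, and is bounded independently of $D$.

Let $J=\phi_{[0,t]}p$. Since $\tilde f-A$ is bounded, there is a constant $C$ such that the chord of $\tilde f^kJ$ has length within $C$ of $|\mu|^kD$, and $\operatorname{diam}\tilde f^kJ\le2|\mu|^kD+C$. Choose $r>0$ so that $|\rho-\theta|\le|\theta|/2$ on chords of length at least $r$. Let $n$ be the largest integer with $|\mu|^nD\ge r+C$.

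The arc $\tilde f^nJ$ has bounded diameter and chord at least $r$. By Proposition 3.1(d), its duration lies in a fixed compact subset of $(0,\infty)$. So its value of $\Theta$ is also bounded. But by (2), that value differs from $\Theta(p,t)$ by at least $n|\theta|/2$. Since $n\to\infty$ with $D$, this is a contradiction. ∎

Thus $A$ has three real eigenvalues of distinct moduli. The smallest modulus is less than 1 and the largest is greater than 1. A power of $A$ commutes with $\Phi$, so $\Phi$ preserves the three eigenlines. They descend to line fields on $M$, and the affine map is partially hyperbolic. This last argument applies to any covering satisfying condition 1 of Theorem A, so that theorem is proved for flat and Nil manifolds.

Elements of $\Phi$ are rational and act by $\pm1$ on the eigenlines. They therefore act with the same sign on Galois-conjugate lines.

- In the Nil case, $\Phi$ acts as $\pm I$ on $G/Z(G)$. So the base orbifold is $\mathbb T^2$ or $S^2(2,2,2,2)$.
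- In the flat case, $\Phi$ lies in $\{\pm I\}$ or in $\{\pm I_2\}\times\{\pm1\}$. Since $\Gamma$ acts freely, $-I\notin\Phi$. So $|\Phi|\le2$.

## 6. Sol manifolds

Write $\widetilde M=\mathbb R^2\times\mathbb R$, with coordinates $(v,t)=(x,y,t)$ and metric
$$\lambda^{2t}dx^2+\lambda^{-2t}dy^2+dt^2,\qquad\lambda>1.$$
The translations of $\mathbb R^2$ in $\Gamma=\pi_1(M)$ form a normal subgroup $V\cong\mathbb Z^2$. The quotient $\Gamma/V$ is $\mathbb Z$ or the infinite dihedral group $D_\infty$. Its generating translation acts on $V$ by a hyperbolic matrix $A$, and its reflections exchange the eigenlines of $A$.

Every abelian normal subgroup of a finite-index subgroup of $\Gamma$ lies in $V$. So $f_*$ restricts to an integer matrix $B$ on $V$. If it multiplies the translations of $\Gamma/V$ by $k$, then $BAB^{-1}=A^k$, which forces $k=\pm1$. Thus $f$ induces an automorphism of $\Gamma/V$, and $|\det B|=d$.

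Suppose $\Gamma/V=\mathbb Z$, generated by $s(v,t)=(Av,t-1)$. Write $f_*s=ws^k$ with $w\in V$. Then $f$ is homotopic to the map induced by
$$(v,t)\mapsto(Bv+c,\,kt),\qquad c=(I-A^k)^{-1}w.$$
If $k=1$, then $B$ preserves the eigenlines of $A$. The homotopic map $(v,t)\mapsto(Bv+c,t+T)$ is algebraic, and is partially hyperbolic for large $T$. This applies to every covering satisfying condition 2 of Theorem A. The following proposition completes the proof of that theorem.

**Proposition 6.1.** *The remaining cases, namely $\Gamma/V=\mathbb Z$ with $k=-1$, and $\Gamma/V=D_\infty$, do not occur.*

*Proof.* Put $N=\widetilde M/V=\mathbb T^2\times\mathbb R$. In the first case, let $\sigma:N\to N$ lift $f$, and put $g=\sigma^2$. In the second, let $\sigma$ be a deck reflection. Since $\operatorname{Out}(D_\infty)$ has order two, some lift $g$ of $f^2$ commutes with the deck group.

In both cases:

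- $g$ commutes with $\sigma$ and with the deck translations;
- $t\circ g-t$ and $t\circ\sigma+t$ are bounded;
- $\sigma$ preserves the stable foliation, and its action on $V$ exchanges the eigenlines of $A$.

It follows that $g$ acts on $V$ as a scalar $b$, with $|b|\ge2$. Construct $\mathcal F$ on an oriented finite cover of $M$ that is a mapping torus.

*Suppose $\mathcal F$ has no compact leaves.* By (R8), every stable leaf in $\widetilde M$ lies within bounded distance of a plane of one family, say $\{x=\mathrm{const}\}$. A lift of $\sigma$ is at bounded distance from a bi-Lipschitz affine map exchanging the two families. So every stable leaf is also within bounded distance of a plane $\{y=\mathrm{const}\}$, and hence of a vertical line.

For a stable arc $J$, the $t$-extent of $\tilde g^{-n}J$ is $O(n)$. Its unit neighborhood therefore has volume $O(n)$, contradicting Proposition 3.1(d).

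*Suppose $\mathcal F$ has a compact leaf.* It is an incompressible torus with fundamental group in $V$. Its lifts are periodically placed planes, each contained in a horizontal slab and separating $t=-\infty$ from $t=+\infty$. Orbits of $\psi$ cannot cross them. So $t$ varies by at most a constant $K$ on every stable leaf.

Via $h$, the compact leaf gives a $\pi_1$-injective immersed torus in $N$ tangent to $E$. Let $S$ be its image. Then $g^{-n}S$ is a finite union of images $S'$ of such tori. Each $S'$ separates the ends of $N$. By (R5), $t$ varies by at most $2K$ on each $S'$.

Compose $\sigma$ with a deck translation so that $\sigma^{-1}S$ lies entirely above $S$. Every point of $\sigma^{-1}S$ is joined to the upper end by a ray missing $S$. Lifting by $g^n$, every point of $\sigma^{-1}S'$ is joined to the upper end by a ray missing $S'$. So $\sigma^{-1}S'$ cannot lie entirely below $S'$. Since $t\circ\sigma+t$ is bounded, this bounds $\min_{S'}t$ from above, independently of $n$ and $S'$. Symmetrically, $\max_{S'}t$ is bounded from below.

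Hence all the sets $g^{-n}S$ lie in one slab. Let $J\subset\widetilde M$ be a stable arc over $S$. The arcs $\tilde g^{-n}J$ stay over that slab, where $\tilde g$ differs from $(v,t)\mapsto(bv,t)$ by a bounded Euclidean amount. Since $|b|\ge2$, they have bounded diameter. This contradicts Proposition 3.1(d). ∎

## 7. Examples

Sections 4–6 prove necessity in Theorem B. It remains to construct examples.

On a hyperbolic mapping torus, take $(v,t)\mapsto(2v,t+T)$ with $T$ large.

Now let $M=\Gamma\backslash G$ be one of the listed flat or Nil manifolds. Put $\Gamma_0=\Gamma\cap G$, and let $\sigma$ generate $\Phi$. After moving the origin, $\Gamma$ is generated by $\Gamma_0$ and an element $(g_0,\sigma)$, where $g_0$ is central, $\sigma g_0=g_0$ and $g_0^2\in\Gamma_0$.

Choose exponential coordinates, rational with respect to $\Gamma_0$, in which $\sigma=\operatorname{diag}(\pm I_2,\pm1)$. In the Nil case, also require $[e_1,e_2]=e_3$. For a positive integer $Q$, put
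$$B=\begin{pmatrix}1+Q+Q^2&Q\\Q&1\end{pmatrix}.$$
Then $\det B=1+Q$ and $\det(B-I)=-Q^2$. So its eigenvalues satisfy $0<\lambda_1<1<1+Q<\lambda_2$.

Let $A=B\oplus1$ in the flat case, and $A=B\oplus(1+Q)$ in the Nil case. This is an automorphism of $G$ commuting with $\sigma$. For each of finitely many generators $(g,\sigma^i)$ of $\Gamma$, the coordinates of $A(g)g^{-1}$ are rational polynomials in $Q$ without constant term. So $A(g)g^{-1}\in\Gamma_0$ once $Q$ is sufficiently divisible. Then $A\Gamma A^{-1}\subset\Gamma$, and $A$ descends to a partially hyperbolic endomorphism of degree $\det A>1$.

This proves Theorem B. Corollary C follows from Theorem 4.1. ∎
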